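\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assn}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\e}{\varepsilon}
\newcommand{\bv}{\mathbf v}
\newcommand{\bK}{\mathbf K}
\newcommand{\blam}{{\boldsymbol\lambda}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\ux}{\underline x}
\newcommand{\uv}{\underline v}
\newcommand{\osc}{\operatorname{osc}}
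\newcommand{\dv}{\operatorname{div}}

\title{Euler and Navier--Stokes limits for lattice gas automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the equations of fluid dynamics from lattice gas automata such as the Frisch--Hasslacher--Pomeau model. The density is fixed, the particles move deterministically, and the only randomness lies in the on-site collisions. If collisions are carried out with a fixed probability $p<1$, we obtain the compressible Euler equations, and the incompressible Euler equations at Mach number $N^{-a}$ for every $a\in(0,1)$. If $p=N^{a-1}$, we obtain the incompressible Navier--Stokes equations with the viscosity predicted by kinetic theory. The results hold in every dimension $d\ge2$, for as long as the limit is smooth. No stirring is added and no ergodicity is assumed. The new tool is a Boltzmann--Gibbs principle in which free flight takes the place of a spectral gap.
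\end{abstract}

\tableofcontents

\section{Introduction}
\label{s:intro}

A fluid consists of particles that fly freely and collide, and one would like to derive the Euler and Navier--Stokes equations from this picture alone. For dilute hard spheres this has been done by way of the Boltzmann equation \cite{DHM}. At fixed density the problem is open, since local equilibrium is not known to persist; see \cite{PS} for a recent discussion.

The simplest models that retain both free flight and collisions are the lattice gas automata \cite{HPP,FHP}. Each particle has a velocity $v$ from a finite set $\cV$ and moves by $v$ in every time step. Particles at the same site collide, conserving mass and momentum. Frisch, Hasslacher and Pomeau \cite{FHP} argued in 1986 that such an automaton on the triangular lattice, the FHP model, obeys the incompressible Navier--Stokes equations. Their argument and the general theory in \cite{FHHLPR} take local equilibrium for granted, and the viscosity is computed under the hypothesis of molecular chaos \cite{Hen}.

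The rigorous theory has advanced by adding a random walk to the motion of the particles. De Masi, Esposito, Lebowitz and Presutti \cite{DELP} insert random stirring between the steps of the automaton and recover the predicted equations. Esposito, Marra and Yau \cite{EMY} replace free flight by asymmetric simple exclusion and obtain the Navier--Stokes equations for $d\ge3$. Quastel and Yau \cite{QY} extend this to weak solutions, and Beltr\'an and Landim \cite{BL} reach all dimensions by means of mesoscopic jumps. Van Meurs, Tsunoda and Xu \cite{MTX} treat weakly asymmetric nearest-neighbor jumps (see \cite{JLT} for a single species). Given a spectral gap estimate, they show that perturbations of size $N^{-a}$ of half filling solve a system of viscous conservation laws if $a$ is small. In all these works, local equilibrium comes from the random walk. For automata without stirring we know of a kinetic limit \cite{DEP}, but of no hydrodynamic limit.

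In this paper we remove the random walk. We keep the scaling of \cite{MTX}: on a torus of size $N$, a perturbation of size $N^{-a}$ is followed while the particles drift over $N^{1+a}$ lattice spacings. Our setting differs in three respects.
\begin{enumerate}
\item The transport is deterministic. The only noise is in the collisions, which are carried out at each site with probability $p<1$. All viscosity in the limit is created by the collisions.
\item We assume neither a spectral gap nor ergodicity; both fail for the FHP model. The collision rule only has to satisfy semi-detailed balance and a finite linear-algebra condition.
\item We allow every $a\in[0,1)$ and every background density. For $d=2$ this range of $a$ cannot be enlarged.
\end{enumerate}

Our main result is Theorem \ref{t:main}. For $0<a<1$ it yields the incompressible Euler equations if $p$ is fixed, and the incompressible Navier--Stokes equations if $p=N^{a-1}$. For the FHP model at density $\varrho$ per velocity the viscosity is $1/(12\varrho(1-\varrho)^3)$. Theorem \ref{t:comp} yields the compressible Euler equations for $a=0$. Both follow from Theorem \ref{t:chaos}, which states that the automaton follows the lattice Boltzmann equation over hydrodynamic times.

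We use Yau's relative entropy method \cite{Yau}, and the main step is a Boltzmann--Gibbs principle (Theorem \ref{t:BG}). The usual proofs are not available, because the Dirichlet form of the collisions acts on one site at a time and says nothing about spatial structure. We argue as follows. The total entropy production is small, so the collisions hardly change the \emph{law} of the process. The law is therefore transported by free flight over long times. In a qualitative form, this separation of the noise from the deterministic motion goes back to \cite{OVY,FFL}. A free flight of random duration spreads a correlation along a line. The balance of collisions allows us to exchange one velocity for others, at the price of correlations of higher order. We alternate these two operations on a growing sequence of scales. After a bounded number of steps, every correlation is spread so thinly that the relative entropy controls it. The strategy of spreading a correlation until a concentration estimate applies is due to Jara and Menezes \cite{JM}, who use the exclusion dynamics for the spreading.

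Two problems remain open. Our method needs $p<1$, so it does not cover the original FHP rule, in which triple collisions always take place. It also does not reach $a=1$, which is the Navier--Stokes scaling for fixed $p$. There one expects a Green--Kubo viscosity for $d\ge3$, as in \cite{EMY}, and a divergent one for $d=2$, as in \cite{LRY}.

Section \ref{s:setting} describes the model and states the results. Section \ref{s:ent} reduces them to the Boltzmann--Gibbs principle, which is proved in Section \ref{s:BG}. Section \ref{s:ex} verifies the assumptions for examples in dimensions $2$, $3$ and $4$, and Appendix \ref{a:eq} collects facts about a single site.

\section{Setting and main result}
\label{s:setting}

Let $d\ge2$ and let $\LL\subset\R^d$ be a lattice of rank $d$, such as $\Z^d$ or the triangular lattice. The discrete torus $\T_N:=\LL/N\LL$ has $N^d$ sites, and $\T:=\R^d/\LL$ carries the normalized Lebesgue measure. Fix a finite velocity set $\cV\subset\LL$. The state of one site is an element of $\Omega:=\{0,1\}^\cV$, and the configuration space is $X_N:=\Omega^{\T_N}$. We call a pair $(x,v)\in\T_N\times\cV$ a \emph{channel}, and write $\eta_x(v)$ for its occupation number.

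The collision rule is a stochastic matrix $A$ on $\Omega$; it may be a permutation. Given $p=p_N\in(0,1)$, set
\begin{equation}\label{K}
K:=(1-p)I+pA .
\end{equation}
We write $K_x$ for the kernel on $X_N$ which applies $K$ at the site $x$ only, and use the same convention for other matrices on $\Omega$. One time step of the automaton consists of a collision step, with kernel $\bK:=\prod_xK_x$, followed by the streaming step
\[
(S\eta)_x(v):=\eta_{x-v}(v).
\]
We denote the law at time $t\in\{0,1,2,\dots\}$ by $\mu_t$, and the law after the next collision step by $\mu_t'$. Thus
\[
\mu_t'=\mu_t\bK,\qquad \mu_{t+1}=\mu_t'\circ S^{-1}.
\]

\subsection{Conserved quantities}

For $v\in\cV$ set $\bv:=(1,v)\in\R^{d+1}$, so that $\sum_v\bv\,\xi(v)$ is the mass and momentum of $\xi\in\Omega$. A function $\psi\in\R^\cV$ is a \emph{collision invariant} if
\[
\sum_v\psi(v)\xi(v)=\sum_v\psi(v)\xi'(v)\qquad\text{whenever }A(\xi,\xi')>0 .
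\]
We require that the functions $v\mapsto\blam\cdot\bv$ with $\blam\in\R^{d+1}$ are collision invariants, and that $A$ is doubly stochastic. The latter is the semi-detailed balance condition of \cite{FHHLPR}. It implies that $\Omega$ splits into closed communicating classes of $A$. Let $\Pi$ be the stochastic matrix which replaces $\xi$ by a uniform sample from its class. Then $\Pi A=A\Pi=\Pi$.

\subsection{Invariant measures}

For $f\in(0,1)^\cV$ let $m_f$ be the product Bernoulli measure on $\Omega$ with means $f(v)$. A \emph{profile} is a map $f:\T_N\times\cV\to(0,1)$, and $\nu_f$ is the product Bernoulli measure on $X_N$ with means $f(x,v)$. Set
\[
\theta(z):=\frac{e^z}{1+e^z},\qquad \theta_\blam(v):=\theta(\blam\cdot\bv),\qquad \chi(z):=z(1-z).
\]
The measure $m_{\theta_\blam}$ is invariant under $A$. In particular, for each constant $\varrho\in(0,1)$ the measure $\nu_\varrho$ is invariant under $S$ and under every $K_x$.

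The Boltzmann collision operator is the polynomial map
\[
Q(f)(v):=\sum_{\xi,\xi'\in\Omega}m_f(\xi)A(\xi,\xi')\big(\xi'(v)-\xi(v)\big).
\]
It vanishes at every $\theta_\blam$ and takes values in
\[
\cN:=\Big\{g\in\R^\cV:\sum_v\bv\,g(v)=0\Big\}.
\]
Under Assumption \ref{a:coll} below, its derivative $\cL_\blam:=DQ(\theta_\blam)$ restricts to a bijection of $\cN$, whose inverse we denote by $\cL_\blam^{-1}$. These facts are proved in Appendix \ref{a:eq}.

\subsection{Informal derivation of the incompressible limit}

If the law remained a product measure $\nu_{f_t}$, then $f_t$ would solve the lattice Boltzmann equation
\begin{equation}\label{LBE}
f_{t+1}(x+v,v)=f_t(x,v)+p\,Q\big(f_t(x,\cdot)\big)(v).
\end{equation}
The mean free path is of order $1/p$, so the Knudsen number is
\[
\kappa:=\frac1{pN}.
\]
For small $\kappa$ one expects $f_t(x,\cdot)\approx\theta_{\blam(t/N,x/N)}$, where $\blam(\tau,u)$ solves the compressible Euler equations of the automaton,
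\begin{equation}\label{CE}
\sum_v\bv\,(\partial_\tau+v\cdot\nabla)\,\theta(\blam\cdot\bv)=0 .
\end{equation}

For the incompressible limit, fix a density $\varrho=\theta(\lambda_*)\in(0,1)$ and write $\cL:=\cL_{(\lambda_*,0)}$. With $\e:=N^{-a}$ as the Mach number, we look for a chemical potential of the form $(\lambda_*,\e\varphi(\e t/N,x/N))$. Suppose that $\kappa/\e\to\beta$ and that $\cV$ is isotropic, with the constants $b_2,b_4$ of Assumption \ref{a:iso} below. Then an expansion of \eqref{LBE}, which we carry out in Section \ref{s:hilbert}, leads to
\begin{equation}\label{NS}
\partial_\tau\varphi+(1-2\varrho)\frac{b_4}{b_2}(\varphi\cdot\nabla)\varphi+\nabla P=\beta\cA\varphi,\qquad \dv\varphi=0 .
\end{equation}
The viscous term is
\begin{equation}\label{visc}
\cA\varphi:=-\frac1{b_2}\sum_v v\,(v\cdot\nabla)\big(\cL^{-1}s_\varphi\big)(v),\qquad s_\varphi(v):=(v\cdot\nabla)(v\cdot\varphi).
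\end{equation}
Note that $s_\varphi\in\cN$ because $\dv\varphi=0$. For $\varrho\ne\frac12$, the coefficient of the convection term is removed by multiplying $\varphi$ by a constant.

\subsection{Assumptions}

The first assumption concerns a single site. It can be checked by computing the rank of a matrix.

\begin{assn}[Collisions]\label{a:coll}
The matrix $A$ is doubly stochastic. Its collision invariants are exactly the functions $v\mapsto\blam\cdot\bv$ with $\blam\in\R^{d+1}$.
\end{assn}

The second is the condition that led \cite{FHP} to the triangular lattice. It makes the convection term rotation invariant.

\begin{assn}[Isotropy]\label{a:iso}
We have $\cV=-\cV$, and there are $b_2,b_4>0$ such that for all $e\in\R^d$
\[
\sum_v(v\cdot e)^2=b_2|e|^2,\qquad \sum_v(v\cdot e)^4=3b_4|e|^4 .
\]
\end{assn}

The third fixes the scaling.

\begin{assn}[Scaling]\label{a:scal}
We have $\e=N^{-a}$ for a fixed $a\in[0,1)$, and $\sup_Np_N<1$. As $N\to\infty$, we have $\kappa\to0$ and $\kappa/\e\to\beta\in[0,\infty)$.
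\end{assn}

The two main cases are a fixed $p\in(0,1)$, for which $\beta=0$, and $p=N^{a-1}$ with $a>0$, for which $\beta=1$.

To give examples, let $\cV$ consist of $q\ge2$ pairs $\{v,-v\}$ with $v\neq0$, and consider the following \emph{reversal rule}. A state which consists of exactly one such pair is replaced by one of the other $q-1$ pairs, chosen uniformly. In any other state of zero momentum, all velocities are reversed. States of nonzero momentum are left unchanged.

\begin{prop}\label{p:ex}
Let $A$ be the reversal rule for one of the following velocity sets:
\begin{enumerate}[label=(\alph*)]
\item $d=2$, the six unit vectors of the triangular lattice (the FHP model);
\item $d=3$, the $54$ vectors obtained from $(2,0,0)$, $(2,1,0)$ and $(2,1,1)$ by permutations and sign changes;
\item $d=4$, the $24$ vectors $\pm e_i\pm e_j$ with $i<j$.
\end{enumerate}
Then Assumptions \ref{a:coll} and \ref{a:iso} hold, with $b_4/b_2=\frac14$, $\frac{13}{12}$ and $\frac13$ respectively. For divergence-free $\varphi$,
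\begin{equation}\label{viscex}
\cA\varphi=\frac{b_4}{b_2}\,\frac{q-1}{2q\,\varrho(1-\varrho)^{2q-3}}\,\Delta\varphi .
\end{equation}
\end{prop}

For the FHP model, \eqref{NS} therefore reads
\[
\partial_\tau\varphi+\frac{1-2\varrho}4(\varphi\cdot\nabla)\varphi+\nabla P=\frac{\beta}{12\varrho(1-\varrho)^3}\Delta\varphi,\qquad\dv\varphi=0 .
\]

\subsection{Main result}

The relative entropy is $H(\mu|\nu):=\sum_\eta\mu(\eta)\log(\mu(\eta)/\nu(\eta))$.

\begin{thm}[Main]\label{t:main}
Let Assumptions \ref{a:coll}, \ref{a:iso} and \ref{a:scal} hold with $0<a<1$. Let $(\varphi,P)$ be a smooth solution of \eqref{NS} on $[0,\tau_0]\times\T$, and let $\nu_t^N$ be the product measure with means
\[
\theta\Big(\lambda_*+N^{-a}\,v\cdot\varphi\Big(\frac t{N^{1+a}},\frac xN\Big)\Big).
\]
If $H(\mu_0|\nu_0^N)=o(N^{d-2a})$, then
\[
\max_{0\le t\le\tau_0N^{1+a}}H(\mu_t|\nu_t^N)=o(N^{d-2a}).
\]
\end{thm}

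\begin{thm}[Compressible limit]\label{t:comp}
Let Assumptions \ref{a:coll} and \ref{a:scal} hold with $a=0$. Let $\blam$ be a smooth solution of \eqref{CE} on $[0,\tau_0]\times\T$, and let $\nu_t^N$ be the product measure with means $\theta(\blam(t/N,x/N)\cdot\bv)$. If $H(\mu_0|\nu_0^N)=o(N^d)$, then $\max_{0\le t\le\tau_0N}H(\mu_t|\nu^N_t)=o(N^d)$.
\end{thm}

The entropy bound implies a law of large numbers for the momentum.

\begin{cor}\label{c:LLN}
In the setting of Theorem \ref{t:main}, let $\tau\in[0,\tau_0]$ and $t=\lfloor\tau N^{1+a}\rfloor$. For every continuous $F:\T\to\R^d$,
\[
E_{\mu_t}\bigg[\Big|N^{a-d}\sum_{x,v}F\Big(\frac xN\Big)\cdot v\,\eta_x(v)-b_2\chi(\varrho)\int_\T F(u)\cdot\varphi(\tau,u)\,du\Big|^2\bigg]\to0 .
\]
\end{cor}

\begin{proof}
Under $\nu_t^N$, the momentum at $x$ has mean $\e b_2\chi(\varrho)\varphi+O(\e^2)$. Center the occupation numbers at their $\nu_t^N$-means. By \eqref{linear} below, the centered field has second moment at most $CN^{2a-d}(1+H(\mu_t|\nu_t^N))$. This vanishes, since $2a<d$.
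\end{proof}

\begin{rem}
The proof gives a rate. If $p$ is fixed or $p=N^{a-1}$, then in Theorem \ref{t:main}
\[
H(\mu_t|\nu_t^N)\le C\big(H(\mu_0|\nu_0^N)+N^{d-2a-c}\big),\qquad c=\min\Big\{\frac a2,\frac{1-a}8\Big\}.
\]
\end{rem}

\begin{rem}
For $d=2$ the Euler and Navier--Stokes equations have global smooth solutions. For the FHP model, $\tau_0$ is therefore arbitrary. If $d=2$ and $a=1$, then the field in Corollary \ref{c:LLN} has fluctuations of order one already under $\nu_0^N$, and the corollary is false.
\end{rem}

\subsection{Discussion on the admissible collision rules}

Every doubly stochastic collision kernel with positive diagonal has the form \eqref{K} for some fixed $p<1$. Thus Theorems \ref{t:main} and \ref{t:comp} apply, for instance, to the rule which picks a uniform state among those with the same mass and momentum, provided Assumptions \ref{a:coll} and \ref{a:iso} hold. They also apply to any deterministic table satisfying these assumptions, if it is used with probability $0.99$.

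In \cite{BL,EMY,MTX,QY} the dynamics has to be ergodic at fixed total mass and momentum. Assumption \ref{a:coll} does not imply this. In the FHP model, a configuration which contains only two adjacent velocities never undergoes a collision. The model also has additional conserved quantities, the staggered momenta \cite{Zan}. Our proof does not need to classify such obstructions. It shows that their total effect on the currents is bounded by the relative entropy.

\section{Proof of Theorems \ref{t:main} and \ref{t:comp}: the relative entropy method}
\label{s:ent}

We first show that the automaton follows any approximate solution of \eqref{LBE} which stays close to local equilibrium. In Section \ref{s:hilbert} we construct such solutions.

\begin{thm}[Molecular chaos]\label{t:chaos}
Let Assumptions \ref{a:coll} and \ref{a:scal} hold, and also Assumption \ref{a:iso} if $a>0$. Fix $\tau_0,C_0>0$, $\varrho\in(0,1)$ and a compact set $\Lambda\subset\R^{d+1}$. Let $t_N:=\lfloor\tau_0N/\e\rfloor$, and let $f_0,\dots,f_{t_N}$ be profiles such that for all $t,x,v$
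\begin{gather}
|f_t(x,v)-\varrho|\le C_0\e,\qquad |f_t(x+v,v)-f_t(x,v)|\le C_0\frac\e N,\label{f1}\\
\min_{\blam\in\Lambda}|f_t(x,\cdot)-\theta_\blam|\le C_0\e\kappa .\label{f2}
\end{gather}
Suppose that for $t<t_N$ the residual
\[
r_t(x,v):=f_{t+1}(x+v,v)-f_t(x,v)-p\,Q(f_t(x,\cdot))(v)
\]
satisfies $|r_t|\le\omega_N\e^2/N$ with $\omega_N\le1$. If $N$ is large and $H(\mu_0|\nu_{f_0})\le N^d\e^2$, then
\[
\max_{t\le t_N}H(\mu_t|\nu_{f_t})\le C\big(H(\mu_0|\nu_{f_0})+N^d\e^2(\omega_N^2+\delta_N)\big),
\]
where $\delta_N:=\kappa^{1/2}+N^{-(1-a)/8}$.
\end{thm}

\subsection{Notation}

From now on $N$ is large. Constants $c,C>0$ may depend on the model and on the fixed quantities in the hypotheses, but not on $N$, $t$ or $\mu_0$. By \eqref{f2} and $\kappa\to0$, all profiles below take values in a fixed compact subset of $(0,1)$. Channels are denoted by $\alpha=(x,v)$, and we write $\eta_\alpha:=\eta_x(v)$ and $f_\alpha:=f(x,v)$. We fix a total order on the channels.

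\subsection{Preliminary computations}

For a probability measure $\mu$ on $X_N$, let $\zeta_\alpha:=E_\mu[\eta_\alpha\,|\,\eta_{\alpha'},\ \alpha'<\alpha]$. By the chain rule, $H(\mu|\nu_f)$ is the sum over $\alpha$ of the expected relative entropies of the Bernoulli laws with means $\zeta_\alpha$ and $f_\alpha$. Each of these lies between $2(\zeta_\alpha-f_\alpha)^2$ and $(\zeta_\alpha-f_\alpha)^2/\chi(f_\alpha)$. Hence
\begin{equation}\label{chain}
2\sum_\alpha E_\mu(\zeta_\alpha-f_\alpha)^2\le H(\mu|\nu_f)\le C\sum_\alpha E_\mu(\zeta_\alpha-f_\alpha)^2 .
\end{equation}
In particular, for two profiles $f$ and $f'$,
\begin{equation}\label{triangle}
H(\mu|\nu_{f'})\le C\Big(H(\mu|\nu_f)+\sum_\alpha(f_\alpha-f'_\alpha)^2\Big).
\end{equation}
Since the $\eta_\alpha-\zeta_\alpha$ are martingale differences under $\mu$, we also obtain, for real numbers $c_\alpha$,
\begin{equation}\label{linear}
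E_\mu\Big(\sum_\alpha c_\alpha(\eta_\alpha-f_\alpha)\Big)^2\le2\big(1+H(\mu|\nu_f)\big)\sum_\alpha c_\alpha^2 .
\end{equation}

In the setting of Theorem \ref{t:chaos}, \eqref{triangle} gives
\begin{equation}\label{H0}
H(\mu_0|\nu_\varrho)\le CN^d\e^2 .
\end{equation}
This has two consequences. First, let $\mu$ be obtained from $\mu_0$ by any sequence of kernels preserving $\nu_\varrho$. Relative entropy does not increase under Markov kernels, so by \eqref{triangle}
\begin{equation}\label{apriori}
H(\mu|\nu_f)\le CN^d\e^2\qquad\text{for every profile $f$ with }|f-\varrho|\le C\e .
\end{equation}
Second, the entropy productions
\[
\cE_t:=H(\mu_t|\nu_\varrho)-H(\mu_t'|\nu_\varrho)=H(\mu_t|\nu_\varrho)-H(\mu_{t+1}|\nu_\varrho)\ge0
\]
have sum at most $CN^d\e^2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{sumE}
\sum_{t\le CN/\e}\sqrt{\cE_t}\le C\sqrt{N^{d+1}\e}.
\end{equation}

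\subsection{Entropy production}

Let $H_t:=H(\mu_t|\nu_{f_t})$. For $t<t_N$ set $\vartheta_t(x,v):=f_{t+1}(x+v,v)$. The streaming step maps $\nu_{\vartheta_t}$ to $\nu_{f_{t+1}}$, so
\begin{equation}\label{Hshift}
H_{t+1}=H(\mu_t'|\nu_{\vartheta_t})=H(\mu_t\bK|\nu_{f_t}\bK)+E_{\mu_t'}\Big[\log\frac{\nu_{f_t}\bK}{\nu_{\vartheta_t}}\Big].
\end{equation}
The first term on the right is at most $H_t$. Both measures in the logarithm are products over sites. Using $\log z\le z-1$ at each site, we get
\begin{equation}\label{Hstep}
H_{t+1}-H_t\le\sum_xE_{\mu_t'}[\phi_{t,x}(\eta_x)],\qquad
\phi_{t,x}:=\frac{m_{f_t(x,\cdot)}K}{m_{\vartheta_t(x,\cdot)}}-1 .
\end{equation}

Fix $t$ and $x$, and abbreviate $f=f_t(x,\cdot)$ and $\vartheta=\vartheta_t(x,\cdot)$. By \eqref{f2} and the invariance of $m_{\theta_\blam}$,
\[
m_fK-m_f=p\,(m_f-m_{\theta_\blam})(A-I)=O(p\e\kappa)=O(\e/N).
\]
Likewise $pQ(f)=O(\e/N)$, and hence
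\begin{equation}\label{thetaf}
|\vartheta_t(x,v)-f_t(x,v)|\le C\e/N .
\end{equation}
It follows that $|\phi_{t,x}|\le C\e/N$.

We expand $\phi_{t,x}$ in the orthogonal basis $\prod_{v\in B}(\xi(v)-\vartheta(v))$, $B\subset\cV$, of $L^2(m_\vartheta)$. The constant term vanishes. Under $m_fK$ the mean of $\xi(v)$ is $f(v)+pQ(f)(v)$, so the coefficient for $B=\{v\}$ is $-r_t(x,v)/\chi(\vartheta(v))$. All other coefficients are $O(\e/N)$. By \eqref{chain} and \eqref{Hshift}, the linear terms contribute to \eqref{Hstep} at most
\[
C\omega_N\frac{\e^2}N\sqrt{N^dH_{t+1}}\le C\frac\e N\big(H_{t+1}+\omega_N^2N^d\e^2\big).
\]
Therefore, with deterministic coefficients $|w_B(t,x)|\le C$,
\begin{multline}\label{Hstep2}
H_{t+1}-H_t\le C\frac\e N\big(H_{t+1}+\omega_N^2N^d\e^2\big)\\
+\frac\e N\sum_{|B|\ge2}\sum_xw_B(t,x)\,E_{\mu_t'}\Big[\prod_{v\in B}\big(\eta_x(v)-\vartheta_t(x,v)\big)\Big].
\end{multline}

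\subsection{Application of the Boltzmann--Gibbs principle}

\begin{proof}[Proof of Theorem \ref{t:chaos}]
Set $\vartheta_t:=\vartheta_{t_N-1}$ for $t\ge t_N$. By \eqref{f1}, \eqref{f2}, \eqref{thetaf} and $\kappa\ge1/N$, the profiles $\vartheta_t$ satisfy hypothesis \eqref{vt} of Theorem \ref{t:BG}. We sum \eqref{Hstep2} over $t<t_1$ and apply that theorem to each $B$. In view of \eqref{Hshift}, this gives for every $t_1\le t_N$
\[
H_{t_1}\le H_0+C\frac\e N\sum_{t=1}^{t_1}H_t+CN^d\e^2(\omega_N^2+\delta_N).
\]
The term with $t=t_1$ is absorbed into the left-hand side. Since $t_N\e/N\le\tau_0$, the discrete Gronwall lemma finishes the proof.
\end{proof}

\subsection{Construction of the profiles}
\label{s:hilbert}

We use a truncated Hilbert expansion, as is classical for the Boltzmann equation \cite{DEL} and for lattice Boltzmann schemes \cite{JY}. Only consistency has to be checked, because Theorem \ref{t:chaos} provides the stability.

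\begin{proof}[Proof of Theorem \ref{t:comp}]
Here $\e=1$. By \eqref{CE}, the function $k(v):=(\partial_\tau+v\cdot\nabla)\theta_\blam(v)$ takes values in $\cN$. Set $F:=\theta_\blam+\kappa\cL_\blam^{-1}k$ and $f_t(x,\cdot):=F(t/N,x/N)$. Then \eqref{f1} and \eqref{f2} hold, with $\varrho=\frac12$ say. Since $Np=\kappa^{-1}$, Taylor's formula gives
\[
Nr_t=\big(k+O(\kappa+N^{-1})\big)-\kappa^{-1}Q(F)=O(\kappa).
\]
So Theorem \ref{t:chaos} applies with $\omega_N=C\kappa$. The profile $f_t$ differs by $O(\kappa)$ from the means of $\nu_t^N$. By \eqref{triangle} we may pass between $\nu_{f_t}$ and $\nu_t^N$ in both the hypothesis and the conclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Write $\chi=\chi(\varrho)$, and set
\[
\tilde P:=P-(1-2\varrho)\frac{b_4}{2b_2}|\varphi|^2,\qquad g_1:=\chi\cL^{-1}s_\varphi .
\]
With a smooth $\cN$-valued function $g_2$ to be chosen below, define
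\[
F(v):=\theta\big(\lambda_*+\e\,v\cdot\varphi+\e^2\tilde P\big)+\e\kappa\big(g_1(v)+\e g_2(v)\big),
\]
and $f_t(x,\cdot):=F(\e t/N,x/N)$. Then \eqref{f1} and \eqref{f2} hold.

Let $\omega:=\e+(\e N)^{-1}+|\kappa/\e-\beta|$, which tends to zero. We have $\theta'(\lambda_*)=\chi$ and $\theta''(\lambda_*)=\chi(1-2\varrho)$. Hence, in $C^2([0,\tau_0]\times\T)$,
\begin{gather*}
F(v)=\varrho+\e\chi\,v\cdot\varphi+\e^2h(v)+O(\e^2\omega),\\
h(v):=\chi\tilde P+\tfrac12\chi(1-2\varrho)(v\cdot\varphi)^2+\beta g_1(v).
\end{gather*}
The second derivatives of $F$ are $O(\e)$. With $k(v):=\chi\,v\cdot\partial_\tau\varphi+v\cdot\nabla h(v)$, we therefore have
\begin{equation}\label{exp1}
N\big(f_{t+1}(x+v,v)-f_t(x,v)\big)=\e\chi s_\varphi(v)+\e^2k(v)+O(\e^2\omega).
\end{equation}
On the other hand, $Q$ vanishes at the first term of $F$, and $\kappa\le C\e$. Thus
\begin{equation}\label{exp2}
Np\,Q(F)=\e\cL g_1+\e^2(\cL g_2+k')+O(\e^3),
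\end{equation}
where $k'$ is the second derivative of $Q$ at the constant $\varrho$ in the directions $(\chi\,v\cdot\varphi)_v$ and $g_1$. Since $Q$ takes values in $\cN$, so does $k'$. The terms of order $\e$ in \eqref{exp1} and \eqref{exp2} agree by the choice of $g_1$.

We claim that $k\in\cN$. The odd moments of $\cV$ vanish and $g_1\in\cN$, so $\sum_vk(v)=0$. By polarization of Assumption \ref{a:iso},
\begin{equation}\label{fourth}
\sum_vv_iv_j=b_2\delta_{ij},\qquad \sum_vv_iv_jv_kv_l=b_4(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}).
\end{equation}
As $\dv\varphi=0$, this gives $\sum_vv\,(v\cdot\nabla)(v\cdot\varphi)^2=b_4\big(2(\varphi\cdot\nabla)\varphi+\nabla|\varphi|^2\big)$. Consequently, by \eqref{visc} and \eqref{NS},
\[
\sum_vv\,k(v)=\chi b_2\Big(\partial_\tau\varphi+(1-2\varrho)\frac{b_4}{b_2}(\varphi\cdot\nabla)\varphi+\nabla P-\beta\cA\varphi\Big)=0 .
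\]
This proves the claim.

We now choose $g_2:=\cL^{-1}(k-k')$; neither $k$ nor $k'$ involves $g_2$. Then the terms of order $\e^2$ agree as well, and Theorem \ref{t:chaos} applies with $\omega_N=C\omega$. The profile $f_t$ differs by $O(\e^2)$ from the means of $\nu_t^N$, so \eqref{triangle} concludes the proof.
\end{proof}

\section{Boltzmann--Gibbs principle}
\label{s:BG}

We keep the assumptions on the model from Theorem \ref{t:chaos}. Of the initial law we use only \eqref{H0}, with its consequences \eqref{apriori} and \eqref{sumE}.

\begin{thm}\label{t:BG}
Let $(\vartheta_t)_{t\ge0}$ be profiles such that for all $t,x,v$
\begin{equation}\label{vt}
\begin{gathered}
|\vartheta_t(x,v)-\varrho|\le C\e,\qquad |\vartheta_{t+1}(x+v,v)-\vartheta_t(x,v)|\le C\frac\e N,\\
\min_{\blam\in\Lambda}|\vartheta_t(x,\cdot)-\theta_\blam|\le C\e\kappa .
\end{gathered}
\end{equation}
Let $B\subset\cV$ with $|B|\ge2$, let $t_1\le\tau_0N/\e$, and let $|w(t,x)|\le1$. Then
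\begin{multline*}
\bigg|\sum_{t<t_1}\sum_xw(t,x)\,E_{\mu_t'}\Big[\prod_{v\in B}\big(\eta_x(v)-\vartheta_t(x,v)\big)\Big]\bigg|\\
\le C\sum_{t<t_1}H(\mu_t'|\nu_{\vartheta_t})+CN^{d+1}\e\,\delta_N .
\end{multline*}
\end{thm}

We prove the theorem at the end of the section. The two operations described in the introduction are the subject of Lemmas \ref{l:flight} and \ref{l:coll}, and Lemma \ref{l:round} combines them. They rest on two general estimates, one for polynomials and one for the collision step.

A \emph{polynomial centered at} a profile $f$ is a function
\[
F=\sum_Uw_U\bar\eta_U,\qquad \bar\eta_U:=\prod_{\alpha\in U}(\eta_\alpha-f_\alpha),
\]
where $U$ runs over sets of channels. Its degree is the largest $|U|$ with $w_U\ne0$. We set
\[
\|F\|_1:=\max_\alpha\sum_{U\ni\alpha}|w_U|,\qquad \|F\|_2^2:=\sum_{U\neq\emptyset}w_U^2,
\]
and note that $\|F\|_2\le CN^{d/2}\|F\|_1$. For any function $F$ on $X_N$, let $\osc_xF$ be its oscillation as $\eta_x$ ranges over $\Omega$. This is a function of the remaining sites. The next lemma is proved by revealing the channels one at a time, as in Marton's approach to concentration \cite{Mar}.

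\begin{lem}\label{l:poly}
Let $\mu$ be a probability measure on $X_N$ and $H:=H(\mu|\nu_f)$. For polynomials centered at $f$ of degree at most $n$ the following hold, with $C$ depending only on $n$ and $\cV$.
\begin{enumerate}[label=(\roman*)]
\item Let $G_j=\sum_Uw_{j,U}\bar\eta_U$ be a finite family such that $\sum_U|w_{j,U}|\le M$ for all $j$ and $\sum_j\sum_{U\ni\alpha}|w_{j,U}|\le M$ for all $\alpha$. Then
\[
\sum_jE_\mu G_j^2\le C\Big(\sum_{j,U}w_{j,U}^2+M^2H\Big).
\]
\item If $F$ has no constant term, then $|E_\mu F|\le C\big(\|F\|_1H+\|F\|_2\sqrt H\big)$.
\item $\sum_xE_\mu(\osc_xF)^2\le C\big(\|F\|_1^2H+\|F\|_2^2\big)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We use induction on $n$, the case $n=0$ being trivial. Let
\[
G_{j,\alpha}:=\sum_{U:\max U=\alpha}w_{j,U}\bar\eta_{U\setminus\{\alpha\}},\qquad W_{j,\alpha}:=\sum_{U:\max U=\alpha}|w_{j,U}| .
\]
Then $G_{j,\alpha}$ depends only on channels before $\alpha$, we have $|G_{j,\alpha}|\le W_{j,\alpha}$, and
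\[
G_j=w_{j,\emptyset}+\sum_\alpha(\eta_\alpha-\zeta_\alpha)G_{j,\alpha}+\sum_\alpha(\zeta_\alpha-f_\alpha)G_{j,\alpha}.
\]
The terms of the first sum are orthogonal in $L^2(\mu)$. The square of the second sum is at most $M\sum_\alpha W_{j,\alpha}(\zeta_\alpha-f_\alpha)^2$. Since $\sum_jW_{j,\alpha}\le M$, \eqref{chain} gives
\[
\sum_jE_\mu G_j^2\le3\sum_jw_{j,\emptyset}^2+3\sum_{j,\alpha}E_\mu G_{j,\alpha}^2+3M^2H .
\]
The family $(G_{j,\alpha})$ has degree at most $n-1$ and satisfies the hypotheses with the same $M$. The induction hypothesis now yields (i).

(ii) Write $F=\sum_\alpha(\eta_\alpha-f_\alpha)G_\alpha$ in the same way. Then $E_\mu F=\sum_\alpha E_\mu[(\zeta_\alpha-f_\alpha)G_\alpha]$. Apply the Cauchy--Schwarz inequality, \eqref{chain}, and (i) with $M=\|F\|_1$.

(iii) Write $F=F_x+\sum_D\bar\eta_DG_{x,D}$, where $D$ runs over the nonempty sets of channels at $x$, and where $F_x$ and $G_{x,D}$ do not depend on $\eta_x$. Then $\osc_xF\le2\sum_D|G_{x,D}|$. Each coefficient of $F$ appears in at most $n$ of the $G_{x,D}$, so (i) applies with $M=n\|F\|_1$.
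\end{proof}

We measure the distance of $\mu$ from equilibrium at the site $x$ by the squared Hellinger distance
\[
\cD_x(\mu):=\sum_\eta\Big(\sqrt{\mu(\eta)}-\sqrt{\mu\Pi_x(\eta)}\Big)^2 .
\]
Suppose that $\Pi_xg=0$ and $|g|\le G$, where $G$ does not depend on $\eta_x$. Then $E_\mu g=\sum_\eta(\mu-\mu\Pi_x)(\eta)g(\eta)$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{ibp}
|E_\mu g|\le2\sqrt{\cD_x(\mu)\,E_\mu G^2}.
\end{equation}

\begin{lem}\label{l:prod}
Let $\mu$ be a probability measure on $X_N$, let $\cE:=H(\mu|\nu_\varrho)-H(\mu\bK|\nu_\varrho)$, and let $\mu^z:=\mu\prod_x((1-z)I+zK_x)$ for $z\in[0,1]$. Then
\begin{equation}\label{prod1}
\sum_x\cD_x(\mu\bK)\le C\cE/p,
\end{equation}
and for every $F:X_N\to\R$
\begin{equation}\label{prod2}
|E_{\mu\bK}F-E_\mu F|^2\le Cp\,\cE\sup_{z\in[0,1]}\sum_xE_{\mu^z}(\osc_xF)^2 .
\end{equation}
\end{lem}

\begin{proof}
We start with one site. Let $m:\Omega\to[0,\infty)$ and $m':=mK$. We use that $K$ is doubly stochastic, together with the inequality $y\log(y/y')-y+y'\ge(\sqrt y-\sqrt{y'})^2$:
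\begin{align*}
\sum_\xi(m\log m-m'\log m')(\xi)
&=\sum_{\xi,\xi'}K(\xi,\xi')\Big(m(\xi)\log\frac{m(\xi)}{m'(\xi')}-m(\xi)+m'(\xi')\Big)\\
&\ge\sum_{\xi,\xi'}K(\xi,\xi')\Big(\sqrt{m(\xi)}-\sqrt{m'(\xi')}\Big)^2\\
&\ge\frac{\min\{p,1-p\}}2\sum_{\xi,\xi'}A(\xi,\xi')\Big(\sqrt{m(\xi)}-\sqrt{m(\xi')}\Big)^2 .
\end{align*}
In the last step we split $K$ as in \eqref{K} and compared both $\sqrt{m(\xi)}$ and $\sqrt{m(\xi')}$ with $\sqrt{m'(\xi')}$. The last sum controls the squared oscillation of $\sqrt m$ on each class. On a class, $\sqrt{m\Pi}$ lies between the minimum and the maximum of $\sqrt m$. Since $\sup_Np_N<1$, the right-hand side is thus at least $cp\sum_\xi(\sqrt m-\sqrt{m\Pi})^2(\xi)$.

We apply this for each configuration outside $x$. Collisions preserve the value of $\nu_\varrho(\eta)$, so
\begin{equation}\label{onesite}
H(\mu|\nu_\varrho)-H(\mu K_x|\nu_\varrho)\ge cp\,\cD_x(\mu).
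\end{equation}

Next we carry out the collisions in a random order. Let $(Z_x)$ be independent and uniform on $[0,1]$, and set $\mu^{(x)}:=\mu\prod_{y:Z_y<Z_x}K_y$. Applying \eqref{onesite} to each $\mu^{(x)}$ and telescoping, we get
\begin{equation}\label{tele}
\sum_x\cD_x(\mu^{(x)})\le C\cE/p\qquad\text{almost surely.}
\end{equation}
The measure $\mu\bK$ is obtained from $\mu^{(x)}$ by a kernel which commutes with $\Pi_x$. Markov kernels do not increase the Hellinger distance. Hence $\cD_x(\mu\bK)\le\cD_x(\mu^{(x)})$, which proves \eqref{prod1}.

For \eqref{prod2} we telescope again:
\[
E_{\mu\bK}F-E_\mu F=p\sum_xE_{\mu^{(x)}}[(A_x-I)F].
\]
Here $\Pi_x(A_x-I)F=0$ and $|(A_x-I)F|\le\osc_xF$. By \eqref{ibp} and \eqref{tele},
\[
|E_{\mu\bK}F-E_\mu F|^2\le Cp\,\cE\sum_xE_{\mu^{(x)}}(\osc_xF)^2 .
\]
Now average over $(Z_y)$. Given $Z_x=z$, the average of $\mu^{(x)}$ agrees with $\mu^z$ on functions that do not depend on $\eta_x$. This gives \eqref{prod2}.
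\end{proof}

We now introduce the objects on which the two operations act. An \emph{array} of order $n\ge2$ consists of velocities $\uv=(v_1,\dots,v_n)\in\cV^n$ and a real function $w(t,\ux)$ of $t\in\Z$ and $\ux=(x_1,\dots,x_n)\in\T_N^n$. We require that $w(t,\ux)=0$ unless $0\le t\le CN/\e$ and the $n$ channels $(x_k,v_k)$ are distinct. (Subscripts on $v$ now label velocities, not coordinates.) We associate with an array
\[
F_t^w:=\sum_{\ux}w(t,\ux)\prod_{k=1}^n\big(\eta_{x_k}(v_k)-\vartheta_t(x_k,v_k)\big),\qquad
\langle w\rangle:=\frac1{N^{d+1}\e}\sum_{t\ge0}E_{\mu_t'}F_t^w .
\]
Its \emph{envelope} is the translation invariant function
\[
\hat w(\ux):=\max_{t\in\Z,\ y\in\T_N}|w(t,x_1+y,\dots,x_n+y)| .
\]
We set $|w|_\infty:=\max\hat w$ and $|w|_1:=\sum_{\ux:x_1=0}\hat w(\ux)$. By translation invariance, the sum of $\hat w$ over $\{\ux:x_k=y\}$ equals $|w|_1$ for all $k$ and $y$.

We say that $w$ has \emph{size} $\sigma\in(0,1]$ if $n$, $|w|_1$ and $|w|_\infty/\sigma$ are bounded independently of $N$. The constants in the next lemmas depend on these bounds. This is harmless, because we will use the lemmas only a bounded number of times. An array of size $\sigma$ satisfies
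\begin{equation}\label{norms}
\|F_t^w\|_1\le C,\qquad \|F_t^w\|_2^2\le CN^d\sigma .
\end{equation}
Finally, $w$ is \emph{separated} if it vanishes unless $x_n\notin\{x_1,\dots,x_{n-1}\}$.

The first operation is a free flight of random duration. Let $T=T_N$ be integers with $1\ll T\ll N$. For large $N$, a vector $\sum_{i=1}^ds_i(u_i-u_i')$ with $u_i,u_i'\in\cV$ and integers $|s_i|\le T$ lies in $N\LL$ only if it is zero. We use this without further mention.

For a tuple of distinct channels, call $s\in\{1,\dots,T\}$ \emph{good} if $x_n+sv_n\ne x_k+sv_k$ for all $k<n$. Each $k$ excludes at most one $s$. Let $\pi_s(\ux)$ be the uniform probability on the good values of $s$. It is translation invariant in $\ux$, and $\pi_s\le2/T$. Define an array with the same velocities by
\[
(\cT w)(t,\ux):=\sum_{s=1}^T\pi_s(\ux-s\uv)\,w(t-s,\ux-s\uv).
\]
Then $\cT w$ is separated, and
\begin{equation}\label{env}
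\widehat{\cT w}(\ux)\le\frac2T\sum_{s=1}^T\hat w(\ux-s\uv).
\end{equation}
In particular, $\cT$ preserves the size. Suppose moreover that $w$ is supported on $\{x_k=x_l\}$ for some $k\ne l$ with $v_k\neq v_l$. Then at most one $s$ contributes to \eqref{env}, so
\begin{equation}\label{gain}
|\cT w|_\infty\le\frac2T|w|_\infty .
\end{equation}

\begin{lem}[Free flight]\label{l:flight}
If $w$ has size $\sigma$, then
\[
|\langle w\rangle-\langle\cT w\rangle|\le C\bigg(T\sqrt{\frac{\sigma+\e^2}{\e N}}+\frac TN\bigg).
\]
\end{lem}

\begin{proof}
For $1\le s\le T$ and $0\le j\le s$ set
\[
F^j_{t,s}:=\sum_{\ux}T\pi_s(\ux)\,w(t,\ux)\prod_{k=1}^n\big(\eta_{x_k+jv_k}(v_k)-\vartheta_t(x_k,v_k)\big).
\]
Then $F_t^w=T^{-1}\sum_sF^0_{t,s}$. Since $F^j_{t,s}\circ S=F^{j-1}_{t,s}$, we have $E_{\mu'_{t+j-1}}F^{j-1}_{t,s}=E_{\mu_{t+j}}F^j_{t,s}$.

The polynomial $F^j_{t,s}$ is centered at a profile within $C\e$ of $\varrho$, and it obeys the bounds \eqref{norms}. By \eqref{prod2}, Lemma \ref{l:poly}(iii) and \eqref{apriori},
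\[
\big|E_{\mu'_{t+j}}F^j_{t,s}-E_{\mu'_{t+j-1}}F^{j-1}_{t,s}\big|\le C\sqrt{\cE_{t+j}\,N^d(\sigma+\e^2)} .
\]
We sum over $j$ and $t$ and use \eqref{sumE}. For each $s$ this yields
\begin{equation}\label{fl1}
\sum_t\big|E_{\mu'_{t+s}}F^s_{t,s}-E_{\mu_t'}F^0_{t,s}\big|\le CN^{d+1}\e\;T\sqrt{\frac{\sigma+\e^2}{\e N}} .
\end{equation}

It remains to change the centering. Let $\tilde F_{t,s}$ be $F^s_{t,s}$ with each $\vartheta_t(x_k,v_k)$ replaced by $\vartheta_{t+s}(x_k+sv_k,v_k)$. By the definition of $\cT$,
\[
\frac1T\sum_{t,s}E_{\mu'_{t+s}}\tilde F_{t,s}=N^{d+1}\e\,\langle\cT w\rangle .
\]
By \eqref{vt}, the two centerings differ by $O(T\e/N)$. So $F^s_{t,s}-\tilde F_{t,s}$ is a polynomial centered at $\vartheta_{t+s}$ with $\|\cdot\|_1\le CT\e/N$. Since $n\ge2$, its constant term is $O(N^d(T\e/N)^2)$. Lemma \ref{l:poly}(ii) and \eqref{apriori} give
\[
\big|E_{\mu'_{t+s}}[F^s_{t,s}-\tilde F_{t,s}]\big|\le CN^d\e^2\,T/N .
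\]
Sum this over the $O(N/\e)$ relevant values of $t$, and combine it with \eqref{fl1}.
\end{proof}

The second operation acts on the last factor of a separated array. Let $J\subset\cV$ be a set which is not contained in an affine hyperplane. Let $\mathcal B(J)$ consist of the singletons $\{u\}$ with $u\in J$ and of all $B\subset\cV$ with $|B|\ge2$.

\begin{lem}[Collision]\label{l:coll}
Let $w$ be separated and of size $\sigma$. For $B\in\mathcal B(J)$ there are arrays $w^B$, whose velocities are $v_1,\dots,v_{n-1}$ followed by the elements of $B$, with the following properties. The array $w^B$ vanishes unless its last $|B|$ positions coincide, it satisfies
\[
|w^B(t,x_1,\dots,x_{n-1},x_n,\dots,x_n)|\le C|w(t,x_1,\dots,x_n)|,
\]
and
\[
\Big|\langle w\rangle-\sum_{B\in\mathcal B(J)}\langle w^B\rangle\Big|\le C\sqrt{(\sigma+\e^2)\kappa/\e}.
\]
\end{lem}

\begin{proof}
For each $t$ and $y$, choose $\blam\in\Lambda$ with $|\vartheta_t(y,\cdot)-\theta_\blam|\le C\e\kappa$. We apply Lemma \ref{l:eq}(iii) to $v_n$, and then replace $\theta_\blam$ by $\vartheta_t(y,\cdot)$ in the resulting identity. This gives, for $\xi\in\Omega$,
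\begin{equation}\label{ident}
\xi(v_n)-\vartheta_t(y,v_n)=\sum_{B\in\mathcal B(J)}c_B(t,y)\prod_{u\in B}\big(\xi(u)-\vartheta_t(y,u)\big)+g_{t,y}(\xi)+e_{t,y}(\xi),
\end{equation}
where $\Pi g_{t,y}=0$, $|c_B|+|g_{t,y}|\le C$ and $|e_{t,y}|\le C\e\kappa$. Define $w^B$ on its support as $c_B(t,x_n)w(t,\ux)$. Its channels are distinct because $w$ is separated.

Write $F_t^w=\sum_y(\eta_y(v_n)-\vartheta_t(y,v_n))G_{t,y}$, where $G_{t,y}$ collects the first $n-1$ factors of the terms with $x_n=y$. As $w$ is separated, $G_{t,y}$ does not depend on $\eta_y$. By Lemma \ref{l:poly}(i) and \eqref{apriori},
\[
\sum_yE_{\mu_t'}G_{t,y}^2\le CN^d(\sigma+\e^2).
\]
Inserting \eqref{ident}, we obtain
\[
F_t^w-\sum_BF_t^{w^B}=\sum_y(g_{t,y}+e_{t,y})(\eta_y)\,G_{t,y}.
\]
We estimate the terms with $g$ by \eqref{ibp} and \eqref{prod1}, and those with $e$ by the Cauchy--Schwarz inequality:
\[
\Big|E_{\mu_t'}\Big[F_t^w-\sum_BF_t^{w^B}\Big]\Big|\le C\Big(\sqrt{\cE_t/p}+\e\kappa N^{d/2}\Big)\sqrt{N^d(\sigma+\e^2)} .
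\]
Sum over $t$ with \eqref{sumE} and divide by $N^{d+1}\e$. The result is $C(\sqrt{\kappa/\e}+\kappa/\e)\sqrt{\sigma+\e^2}$, and $\kappa/\e$ is bounded.
\end{proof}

We will use the freedom in $J$ to force a particle into new directions. This is possible by isotropy.

\begin{lem}\label{l:geom}
Under Assumption \ref{a:iso}, $\cV$ is not contained in the union of two affine hyperplanes.
\end{lem}

\begin{proof}
Let $de$ be the uniform probability measure on the unit sphere. For every polynomial $R$ on $\R^d$ of degree at most $4$,
\[
\sum_vR(v)=\sum_v\int R(|v|e)\,de .
\]
Indeed, it suffices to check this for $R(v)=(v\cdot e')^k$ with $k\le4$. For odd $k$ both sides vanish. For even $k$ both sides are multiples of $|e'|^k$, and they have the same average over unit vectors $e'$.

Suppose that $\ell_1\ell_2=0$ on $\cV$ for two nonconstant affine functions. With $R=(\ell_1\ell_2)^2$ we find that two hyperplanes cover a sphere of positive radius. This is impossible for $d\ge2$.
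\end{proof}

\begin{lem}[One round]\label{l:round}
Let Assumption \ref{a:iso} hold, and let $w$ be separated and of size $\sigma$. Then there is a bounded number of separated arrays $w'$ of size $\max\{\sigma/T,T^{-d}\}$ such that
\[
\Big|\langle w\rangle-\sum_{w'}\langle w'\rangle\Big|\le C\bigg(T\sqrt{\frac{\sigma+\e^2}{\e N}}+\frac TN+\sqrt{(\sigma+\e^2)\frac\kappa\e}\bigg).
\]
If $w$ vanishes for $t\ge t'$, then each $w'$ vanishes for $t\ge t'+dT$.
\end{lem}

\begin{proof}
We perform at most $d$ steps. Before step $i$, each array still in play is separated, has order $n$ and size $\sigma$, and its first $n-1$ velocities are those of $w$. It also carries a list $u_1,\dots,u_{i-1}$ of velocities chosen in the previous steps.

In step $i$ we pick an affine hyperplane which contains the $i\le d$ points $v_1,u_1,\dots,u_{i-1}$. Let $J$ be the set of velocities outside it. By Lemma \ref{l:geom}, $J$ is not contained in a hyperplane. We apply Lemma \ref{l:coll} with this $J$, and then Lemma \ref{l:flight} to each resulting array. There are two cases.
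\begin{itemize}
\item If $|B|\ge2$, then two positions with different velocities coincide before the flight. By \eqref{gain}, the array has size $\sigma/T$ after the flight. We add it to the final collection.
\item If $B=\{u\}$, we set $u_i:=u$ and keep the array in play.
\end{itemize}

Let $w'$ be an array which is still in play after step $d$. By the choice of the sets $J$, the vectors $u_1-v_1,\dots,u_d-v_1$ are linearly independent. Iterating \eqref{env} gives
\[
\widehat{w'}(\ux)\le\frac C{T^d}\sum_{s_1,\dots,s_d=1}^T\hat w\Big(\ux-\sum_{i=1}^ds_i\,(v_1,\dots,v_{n-1},u_i)\Big).
\]
In the argument of $\hat w$, the last position minus the first equals $x_n-x_1-\sum_is_i(u_i-v_1)$. These $T^d$ points are distinct. Hence no two of the arguments are translates of each other, and the sum is at most $|w|_1$. Thus $w'$ has size $T^{-d}$, and we add it to the final collection as well.

Both lemmas were applied a bounded number of times, always to arrays of size $\sigma$. This gives the error bound. Each step extends the support in time by at most $T$.
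\end{proof}

It remains to choose the scales. A flight of length $T$ costs roughly $T\sqrt{\sigma/(\e N)}$, so longer flights become affordable as the size decreases.

\begin{proof}[Proof of Theorem \ref{t:BG}]
Set
\[
\gamma:=\big\lceil(\e N)^{1/8}\big\rceil,\qquad \sigma_k:=\gamma^{-2k},\qquad T_k:=\gamma^{k+1}.
\]
Let $k_*$ be the least $k\ge1$ with $\gamma^{1-k}\le\e$. Since $\gamma\ge N^{(1-a)/8}$, we have $k_*\le2+8a/(1-a)$, which is independent of $N$.

Let $w_0$ be the array whose velocities are the elements of $B$, which equals $w(t,x)$ at $\ux=(x,\dots,x)$ for $0\le t<t_1$, and which vanishes otherwise. It has size $1$, and the left-hand side in the theorem is $N^{d+1}\e|\langle w_0\rangle|$. We first apply Lemma \ref{l:flight} with $T=\gamma^2$. The error is $O(\gamma^{-2})$. By \eqref{gain}, the result is a separated array of size $\sigma_1$.

For $k=1,\dots,k_*-1$ we then apply Lemma \ref{l:round} with $T=T_k$ to all current arrays. (If $a=0$, then $k_*=1$ and this step is void, so Assumption \ref{a:iso} is not needed.) Because $T_k\ge\gamma^2$ and $d\ge2$,
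\[
\max\{\sigma_k/T_k,\ T_k^{-d}\}\le\sigma_{k+1}.
\]
So round $k$ turns arrays of size $\sigma_k$ into arrays of size $\sigma_{k+1}$. For $k<k_*$ we have $\e<\gamma^{1-k}$, and therefore
\[
T_k\le\gamma^2/\e\le CN\gamma^{-6},\qquad T_k\sqrt{\sigma_k+\e^2}\le2\gamma^2 .
\]
In particular $1\ll T_k\ll N$. Using also $\e N\ge c\gamma^8$, $\sigma_k\le\gamma^{-2}$ and $\kappa\le C\e$, we see that the error of round $k$ is at most
\[
C\big(\gamma^{-2}+\gamma^{-6}+\gamma^{-1}+\sqrt{\e\kappa}\big)\le C\delta_N .
\]

We have now written $\langle w_0\rangle$, up to $O(\delta_N)$, as a bounded sum of terms $\langle w'\rangle$. Each $w'$ has size $\sigma_{k_*}\le\e^2\gamma^{-2}$ and vanishes for $t\ge t_2:=t_1+C\gamma^2/\e$. By Lemma \ref{l:poly}(ii) and \eqref{norms},
\[
N^{d+1}\e\,|\langle w'\rangle|\le C\sum_{t<t_2}\Big(H(\mu_t'|\nu_{\vartheta_t})+N^d\e^2\gamma^{-2}\Big).
\]
Since $t_2\le CN/\e$, the second terms add up to at most $CN^{d+1}\e\gamma^{-2}$. By \eqref{apriori}, the entropies with $t_1\le t<t_2$ add up to at most $CN^d\e\gamma^2\le CN^{d+1}\e\gamma^{-6}$. Both bounds are at most $CN^{d+1}\e\delta_N$, which completes the proof.
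\end{proof}

\section{Proof of Proposition \ref{p:ex} on admissible collision rules}
\label{s:ex}

\subsection{The assumptions}

In case (a), the identities $\sum_j\cos^2(\phi+j\pi/3)=3$ and $\sum_j\cos^4(\phi+j\pi/3)=\frac94$, with $j=0,\dots,5$, give $b_2=3$ and $b_4=\frac34$. In cases (b) and (c), $\cV$ is invariant under permutations and sign changes of the coordinates. Assumption \ref{a:iso} then reduces to $\sum_vv_1^4=3\sum_vv_1^2v_2^2$. The sums of $v_1^2$, $v_1^4$ and $v_1^2v_2^2$ are $96,312,104$ in case (b) and $12,12,4$ in case (c).

The reversal rule is a symmetric matrix, and it conserves mass and momentum. Let $\psi$ be a collision invariant. By the collisions of pairs, its even part is constant, so we may assume that $\psi$ is odd. By the reversals,
\begin{equation}\label{zero}
\sum_{v\in B}\psi(v)=0\qquad\text{for every $B\subset\cV$ with }\sum_{v\in B}v=0 .
\end{equation}
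We have to show that $\psi$ is linear.

In case (a) the odd functions form a space of dimension $3$. Three unit vectors with sum zero impose one nontrivial constraint in \eqref{zero}. This leaves only the linear functions.

In case (b) we subtract a linear function so that $\psi(2e_i)=0$ for all $i$. We apply \eqref{zero} to
\begin{gather*}
\{(2,1,0),(-2,1,0),(0,-2,0)\},\qquad\{(2,1,1),(-2,1,-1),(0,-2,0)\},\\
\{(2,1,0),(2,-1,0),(-2,1,1),(-2,-1,-1)\},
\end{gather*}
and to their images under permutations and sign changes. This shows that $\psi$ takes a single value $k_i$ on the eight velocities $v\neq2e_i$ with $v_i=2$. The set $\{(2,1,0),(-1,0,2),(-1,-1,-2)\}$ then gives $k_1+k_3-k_3=0$. In the same way $k_2=k_3=0$, so $\psi=0$.

In case (c), the sets $\{e_i+e_j,\,e_i-e_j,\,-e_i+e_l,\,-e_i-e_l\}$ show that $2k_i:=\psi(e_i+e_j)+\psi(e_i-e_j)$ does not depend on $j$. Adding and subtracting the formulas for $k_i$ and $k_j$ gives $\psi(e_i\pm e_j)=k_i\pm k_j$.

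\subsection{The viscosity}

Let $g\in\R^\cV$ be even with $\sum_vg(v)=0$, and set $G(\xi):=\sum_vg(v)\xi(v)$. Differentiating $m_f$ at the constant $\varrho$ in the direction $g$ gives
\[
\cL g(v)=\frac1{\chi(\varrho)}\sum_{\xi,\xi'}m_\varrho(\xi)G(\xi)A(\xi,\xi')\big(\xi'(v)-\xi(v)\big).
\]
The contributions of a state and of its reversal cancel, since $m_\varrho$ and $G$ agree on them. For a pair $\xi=\{u,-u\}$ we have $m_\varrho(\xi)=\varrho^2(1-\varrho)^{2q-2}$ and $G(\xi)=2g(u)$. The sum of $G$ over all pairs is zero. Hence
\[
\cL g(v)=\varrho(1-\varrho)^{2q-3}\Big(-2g(v)-\frac{2g(v)}{q-1}\Big)=-\frac{2q}{q-1}\varrho(1-\varrho)^{2q-3}g(v).
\]
This applies to $g=s_\varphi$. By \eqref{fourth}, $\sum_vv\,(v\cdot\nabla)s_\varphi(v)=b_4\Delta\varphi$ for divergence-free $\varphi$. Now \eqref{viscex} follows from \eqref{visc}. \qed

\appendix

\section{Properties of $m_{\theta_\blam}$}
\label{a:eq}

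Let Assumption \ref{a:coll} hold. For $\blam\in\R^{d+1}$ we abbreviate $m:=m_{\theta_\blam}$, $\bar\xi(v):=\xi(v)-\theta_\blam(v)$ and $\chi_v:=\chi(\theta_\blam(v))$. The set $\mathcal B(J)$ is defined above Lemma \ref{l:coll}.

\begin{lem}\label{l:eq}
\begin{enumerate}[label=(\roman*)]
\item We have $mA=m$ and $Q(\theta_\blam)=0$. In $L^2(m)$, $\Pi$ is the orthogonal projection onto the functions that are constant on classes.
\item $Q$ takes values in $\cN$, and $\cL_\blam$ restricts to a bijection of $\cN$.
\item Let $v\in\cV$, and let $J\subset\cV$ not be contained in an affine hyperplane. Then there are a function $g$ on $\Omega$ with $\Pi g=0$ and numbers $c_B$ such that
\[
\bar\xi(v)=g(\xi)+\sum_{B\in\mathcal B(J)}c_B\prod_{u\in B}\bar\xi(u).
\]
They can be chosen bounded uniformly for $\blam$ in compact sets.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The weight $m(\xi)$ is proportional to $\exp(\blam\cdot\sum_v\bv\,\xi(v))$, so it is constant on classes. On each class $A$ is doubly stochastic. All three statements follow.

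(ii) The first statement expresses the conservation of mass and momentum. For $\psi\in\R^\cV$ let $\Psi(\xi):=\sum_v\psi(v)\bar\xi(v)$ and $g(v):=\chi_v\psi(v)$. The derivative of $m_f$ at $\theta_\blam$ in the direction $g$ is $m\Psi$. Using $mA=m$, we get
\begin{align*}
\sum_v\psi(v)\,\cL_\blam g(v)&=\sum_{\xi,\xi'}m(\xi)A(\xi,\xi')\Psi(\xi)\big(\Psi(\xi')-\Psi(\xi)\big)\\
&=-\frac12\sum_{\xi,\xi'}m(\xi)A(\xi,\xi')\big(\Psi(\xi')-\Psi(\xi)\big)^2 .
\end{align*}
If $\cL_\blam g=0$, then $\psi$ is therefore a collision invariant. If in addition $g\in\cN$, then $\sum_v\chi_v\psi(v)^2=\sum_v\psi(v)g(v)=0$ by Assumption \ref{a:coll}. So $\cL_\blam$ is injective on $\cN$, and hence bijective.

(iii) The vectors $(1,u)$ with $u\in J$ span $\R^{d+1}$. Choose numbers $c_{\{u\}}$ such that $\chi_v(1,v)=\sum_{u\in J}c_{\{u\}}\chi_u(1,u)$, and set
\[
\ell:=\bar\xi(v)-\sum_{u\in J}c_{\{u\}}\bar\xi(u).
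\]
Let $V\subset L^2(m)$ be the span of all $\bar\xi(u)$, and let $\Pi_V$ be the orthogonal projection onto $V$. The operator $\Pi_V(I-\Pi)$ is self-adjoint and nonnegative on $V$. Its kernel consists of the elements of $V$ that are constant on classes. By Assumption \ref{a:coll}, these are the functions $\sum_u\blam'\cdot(1,u)\,\bar\xi(u)$ with $\blam'\in\R^{d+1}$.

By the choice of the $c_{\{u\}}$, the function $\ell$ is orthogonal to this kernel. Hence $\ell=\Pi_V(I-\Pi)\ell'$ for some $\ell'\in V$. Set $g:=(I-\Pi)\ell'$. Then $\Pi g=0$, and $\ell-g$ is orthogonal to $V$ and to the constants. So $\ell-g$ is a combination of the products with $|B|\ge2$.

The operator depends continuously on $\blam$, and its kernel has constant dimension. Taking $\ell'$ orthogonal to the kernel therefore gives locally uniform bounds.
\end{proof}

\end{document}
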